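\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{jthm}{Theorem}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{An Andr\'e--Oort theorem for Strebel differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strebel's theorem identifies the moduli space of pointed Riemann surfaces with a space of metric ribbon graphs of fixed perimeters. We determine the algebraic subvarieties in which the trivalent graphs with rational edge lengths are Zariski dense. They are the ones given locally by rational linear equations in the edge lengths, and each of them is totally geodesic for the Teichm\"uller metric. In particular, an algebraic curve through infinitely many such points is a Teichm\"uller curve. The main new ingredient is a bound for the height of a Belyi curve that is polynomial in the degree of its field of definition and in the \textit{logarithm} of the degree of the Belyi map, once the genus and the number of zeros and poles are fixed.
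\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A metric ribbon graph determines a Riemann surface: one attaches a half-infinite euclidean cylinder to each boundary cycle. Every pointed surface arises in this way (\cite{Str}).

\begin{jthm}[Strebel]
Let $X$ be a compact Riemann surface of genus $g$ with $n\geq 1$ marked points $p_i$, where $2g-2+n>0$, and let $a_1,\ldots,a_n>0$. There is a unique quadratic differential with double poles at the $p_i$, holomorphic elsewhere, whose critical graph cuts $X$ into half-infinite cylinders of circumference $a_i$ about $p_i$.
\end{jthm}

We call the critical graph, with its edge lengths, the \textit{spine} of $X$. Spines give the cell decomposition of the moduli space $\M_{g,n}$ used by Kontsevich \cite{Kon}. Gupta \cite{Gup} and Gupta--Wolf \cite{GW} extended the construction to poles of higher order, where half-planes take the place of cylinders. All of these are transcendental existence theorems. They leave open how the edge lengths are related to the structure of $\M_{g,n}$ as an algebraic variety. In this paper we take up that question for Strebel's original decomposition.

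Fix $g$ and $n\geq 1$ with $d=3g-3+n\geq 1$, and fix positive \textit{integers} $a_1,\ldots,a_n$. For a trivalent ribbon graph $\Gamma$ of genus $g$ with $n$ labelled faces, let $\Pi_\Gamma$ be the set of positive edge lengths with perimeters $a_i$. If it is not empty, it is an open convex polytope of dimension $2d$. The images of the gluing maps $\Phi_\Gamma:\Pi_\Gamma\to\M_{g,n}$ fill a dense open set.

A point of $\M_{g,n}$ is \textit{special} if its spine is trivalent and has rational edge lengths. An irreducible closed subvariety $V\subset\M_{g,n}$ of complex dimension $b$ is \textit{special} if it contains $\Phi_\Gamma(F)$, where $F$ has real dimension $2b$ and is the intersection of some $\Pi_\Gamma$ with an affine subspace defined over $\Q$. We say that $V$ is \textit{totally geodesic} if each irreducible component of its preimage in Teichm\"uller space contains the Teichm\"uller disk through any two of its points.

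\begin{thm}\label{thm:main}
An irreducible closed subvariety of $\M_{g,n}$ contains a Zariski dense set of special points if and only if it is special. Every special subvariety is totally geodesic.

In particular, an irreducible algebraic curve containing infinitely many special points is a Teichm\"uller curve.
\end{thm}

This has the form of the Andr\'e--Oort theorem for Shimura varieties, with rational spines in place of CM points and the Teichm\"uller metric in place of the locally symmetric one. The counterpart of Siegel's lower bound for class numbers is the following, which allows vertices of any valence.

\begin{thm}\label{thm:galois}
There are $c,\delta>0$, depending only on $g$ and the $a_i$, with the following property. If the edge lengths of the spine of $X\in\M_{g,n}$ are rational with least common denominator $N$, then $X$ is an algebraic point of degree at least $cN^{\delta}$ over $\Q$.
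\end{thm}

We deduce this from a bound for the stable Faltings height $h_F$.

\begin{thm}\label{thm:height}
Let $Y$ be a smooth projective curve of genus $\gamma\geq 1$ and let $f:Y\to\mathbb{P}^1$ be a map of degree $M$, branched only over $0,1,\infty$, with $\#f^{-1}\{0,\infty\}=k$. If $(Y,f)$ is defined over a number field of degree $D$, then
\[
h_F(\mathrm{Jac}\,Y)\leq C(\gamma,k)\,(D\log M)^{3\gamma-2+k}.
\]
\end{thm}

Mulase and Penkava showed that rational spines give curves over $\overline{\Q}$, and that the converse fails (\cite{MP1}, \cite{MP2}). For the related genus one curves attached to Lam\'e operators with dihedral monodromy, Zapponi deduced finiteness in bounded degree from Merel's theorem and studied the bad reduction (\cite{Zap1}, \cite{Zap2}). Javanpeykar \cite{Jav} bounded the height of an arbitrary Belyi curve by a polynomial in $M$, independently of $D$ and $k$. A bound of that size does not suffice for Theorem \ref{thm:galois}.

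Klingler and Lerer \cite{KL} have conjectured an Andr\'e--Oort statement for strata of \textit{holomorphic} abelian differentials. We prove an analogue for Strebel differentials, and not their conjecture. Our special points are torsion values of a section of a family of Prym varieties. The relative Manin--Mumford theorem of Gao and Habegger \cite{GH} shows that a subvariety in which they are dense has dimension at least the relative dimension of the abelian scheme generated by the section. Theorem \ref{thm:main} needs twice that number.

The proof follows the strategy of Pila and Zannier \cite{PZ}, and uses the Ax--Schanuel theorem of \cite{BCFN} and \cite{BT}. It is outlined in \S5 and carried out in \S6--12. Some consequences are given in \S13, along with the cases that Theorem \ref{thm:main} does not cover: higher valence, varying perimeters and poles of higher order.

\section{Background}

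\subsection{Heights}
Fix $\gamma\geq1$ and $k\geq2$. On the stack $\overline{\M}_{\gamma,k}$ over $\Z$, let $\mathcal L$ be the cotangent line at the last marked point $p$. Fix a continuous conjugation-invariant metric on $\mathcal L(\C)$, and a Weil height $h\geq1$ for an ample class on the coarse moduli space.

Let $K$ be a number field of degree $D$. Its absolute values $|\cdot|_v$ extend the usual ones on $\Q$, and $w_v=[K_v:\Q_v]/D$. Let $(Y,P)$ be a smooth $k$-pointed curve over $K$ with a stable model over $\mathcal O_K$. At a finite place $v$ the model gives a norm $\|\cdot\|_v$ on $T_p^*Y$. It also gives a metric graph $\mathcal G_v$, the dual graph of the geometric special fibre. A node $xy=\pi$ gives an edge of length $-\log|\pi|_v$, and each point of $P$ gives an infinite \textit{leg}. Let $\Lambda_v$ be the total length of the edges, not counting legs. At infinite places $\|\cdot\|_v$ comes from the chosen metric.

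\begin{lem}\label{lem:heights}
There is $C=C(\gamma,k)$ such that for every $m\geq 1$ and every nonzero $\xi\in(T_p^*Y)^{\otimes m}$, the height $h=h(Y,P)$ satisfies
\[
h\leq C\max\Big(1,\,-\frac1m\sum_v w_v\log\|\xi\|_v\Big).
\]
Moreover $\sum_{v\nmid\infty}w_v\Lambda_v\leq Ch$ and $h_F(\mathrm{Jac}\,Y)\leq Ch$.
\end{lem}

\begin{proof}
The second entry of the maximum is a height $h_{\mathcal L}$ for $\mathcal L$. Identify $\overline{\M}_{\gamma,k}$ with the universal curve over $\overline{\M}_{\gamma,k-1}$, so that $\mathcal L$ is the relative log dualizing sheaf. By \cite[Theorem 0.4]{Kee}, $\mathcal L$ is big on every irreducible closed subvariety that is not contained in the boundary. By Kodaira's lemma, $h\leq C\max(1,h_{\mathcal L})$ on a dense open subset of any such subvariety. Noetherian induction gives this inequality on all of $\M_{\gamma,k}$.

The sum $\sum w_v\Lambda_v$ is the finite part of the height attached to the boundary divisor, whose archimedean part is bounded below. This gives the second inequality. The third is the comparison of $h_F$ with the height attached to the Hodge bundle \cite{Fal}.
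\end{proof}

\begin{lem}\label{lem:arch}
There is $c=c(\gamma,k)>0$ with the following property. Let $(Y,P)$ be a smooth complex $k$-pointed curve of genus $\gamma$. If $t:U\to\mathbb D$ is a conformal isomorphism from a domain $U\subset Y$ with $U\cap P=\{p\}$ and $t(p)=0$, then $\|dt|_p\|\geq c$.
\end{lem}

\begin{proof}
By compactness we may work near one stable curve. There the fibres carry a coordinate disk $|z|<1$ centered at $p$, which omits the nodes and the other marked points, and $\|dz|_p\|$ is bounded below. The hyperbolic metric $\rho$ of $Y\setminus P$ varies continuously away from nodes and punctures \cite{Wol}. So there is a uniform $R_0\geq1$ such that
\[
\rho\geq \frac{|dz|}{|z|\log(R_0/|z|)}
\]
on $|z|=1/2$. Both sides have curvature $-1$ and their ratio tends to $1$ at $p$. By the maximum principle the inequality holds for $0<|z|\leq 1/2$. On the other hand, the Schwarz lemma gives $\rho\leq |dt|/(|t|\log(1/|t|))$. Write $z=\lambda t+O(t^2)$. Then $\log(R_0/|z|)\geq(1+O(|t|))\log(1/|t|)$, and letting $t\to0$ gives $|\lambda|\leq R_0$.
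\end{proof}

\begin{thm}[{R\'emond \cite[Proposition 2.9]{Rem}}]\label{thm:remond}
There is $C=C(\gamma)$ such that an abelian variety $J$ of dimension $\gamma$ with semistable reduction over a number field of degree $D$ has at most $C\big(D\max(1,h_F(J))\big)^C$ rational torsion points.
\end{thm}

\subsection{Counting}
\textit{Definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. A definable set is a finite union of connected real-analytic submanifolds. In particular it is finite if it is countable.

\begin{thm}[Pila--Wilkie \cite{PW}]\label{thm:pw}
Let $B\subset\R^m$ be definable and let $\epsilon>0$. All but $O(T^\epsilon)$ of the rational points of $B$ of height at most $T$ lie on connected semi-algebraic subsets of $B$ of positive dimension.
\end{thm}

\subsection{Hodge theory}
Let $\V$ be an admissible graded-polarizable variation of mixed Hodge structure, with an integral lattice, on a smooth connected variety $W$. The underlying flat bundle is algebraic, and so are its flat subbundles and global flat sections. Fix $x\in W$, and suppose that the Zariski closure $\G\subset GL(\V_x)$ of the monodromy is connected. We use these facts:

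\begin{itemize}
\item[(H1)] If $\V$ is pure, then $\G$ is reductive \cite{Del}.
\item[(H2)] The global flat sections form a constant sub-variation \cite{SZ}.
\item[(H3)] $\G$ is normal in the generic Mumford--Tate group \cite{And}. Hence its Lie algebra is a sub-variation of $\mathrm{End}(\V)$.
\item[(H4)] In a pure polarized variation, the integral Hodge classes of bounded norm form an algebraic variety finite over the base \cite{CDK}. (Here $\G$ need not be connected.)
\end{itemize}

Let $\Sigma$ be the set of pairs $(w,\tau)$, where $\tau:\V_{w,\C}\to\V_{x,\C}$ is parallel transport along some path. Its Zariski closure $\Omega=\G(\C)\cdot\Sigma$ is a $\G$-torsor over $W$.

\begin{thm}[Ax--Schanuel \cite{BCFN}, \cite{BT}]\label{thm:as}
Let $T\subset\Omega$ be an algebraic subvariety, and let $U$ be an analytic component of $T\cap\Sigma$ whose projection to $W$ is Zariski dense. Then $\dim T\geq\dim U+\dim\G$.
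\end{thm}

\section{Preliminaries}

\subsection{Spines and Belyi functions}
We call a quadratic differential $q$ on $X$ \textit{normalized} if it is holomorphic away from the $p_i$ and has leading term $a_i^2\,dz^2/z^2$ at $p_i$. We say that $q$ is \textit{Strebel} if $-q/4\pi^2$ is the differential in Strebel's theorem.

Let $Y$ be a component of the normalization of the double cover on which $\omega=\sqrt q$ is defined. Either $Y\cong X$, or $Y$ is a double cover with an involution $\iota$. The form $\omega$ has simple poles with residues $\pm a_i$. We write $P$ for its polar set and $\Delta$ for its residue divisor. Its zeros are the points above the zeros of $q$, and there is at least one.

\begin{lem}\label{lem:harm}
$q$ is Strebel if and only if $\mathrm{Re}\,\omega=du$ for a function $u$ on $Y\setminus P$ that vanishes at every zero of $\omega$.
\end{lem}

\begin{proof}
If $q$ is Strebel, then $Y\setminus P$ retracts onto the preimage of the spine, and $\mathrm{Re}\,\omega$ vanishes along this graph. This gives $u$. Conversely, $u$ is a proper submersion from $\{u\neq0\}$ to $\R\setminus\{0\}$. So $\{u\neq0\}$ is a union of punctured disks about $P$, foliated by closed level curves. These curves are horizontal for $-q$. If $Y$ is a double cover then $u\circ\iota=-u$, so in either case the disks embed in $X$.
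\end{proof}

\begin{lem}\label{lem:belyi}
Let $N\geq1$ be an integer. The differential $q$ is Strebel with all edge lengths in $\frac1N\Z$ if and only if there is a rational function $f$ on $Y$ such that
\begin{equation}\label{eq:belyi}
df/f=N\omega\quad\text{and}\quad f=1\text{ at every zero of }\omega .
\end{equation}
Consequently $\mathrm{Aut}(\C)$ permutes the finitely many pairs $(X,q)$ with $q$ Strebel and with a rational spine of given least denominator. These pairs are defined over $\overline\Q$.
\end{lem}

\begin{proof}
The integral of $\omega$ along a lift of an edge of length $x_e$ is $\pm2\pi i x_e$. If all $Nx_e$ are integers, take $f=\exp(N\int_{z_0}\omega)$, where $z_0$ is a zero of $\omega$. Conversely, given $f$, apply Lemma \ref{lem:harm} to $u=\frac1N\log|f|$. Since $f=1$ at both ends of each lifted edge, $Nx_e\in\Z$. The last assertions hold because (\ref{eq:belyi}) is an algebraic condition.
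\end{proof}

Note that $f$ has divisor $N\Delta$ and is branched only over $0,1,\infty$.

\subsection{Period coordinates}
Let $S$ be the variety of pairs $(X,q)$, where $X$ carries a basis of the $3$-torsion of its Jacobian and $q$ is normalized with \textit{simple} zeros. It is smooth, quasi-projective, defined over $\Q$ and of dimension $2d$. Let $\varpi:S\to\M_{g,n}$ be the projection.

Over $S$ the curve $Y$ is a branched double cover. Put $H=H^1(Y;\Q)^-$, where the sign refers to $\iota$. Let $\V\subset H^1(Y\setminus P;\Q)^-$ consist of the classes whose values on small loops about $P$ are $r$ times the coefficients of $\Delta$, for some scalar $r$. We get an exact sequence of admissible variations
\[
0\to H\to\V\xrightarrow{\ r\ }\Q(-1)\to0 .
\]
Let $\A=\{r=1\}$, an affine space over $H$. The class $\theta=[\omega]/2\pi i$ is an algebraic section of $F^1\V_\C$ with values in $\A_\C$.

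In a flat trivialization, $\theta$ is a local biholomorphism from $S$ to $\A_\C$. These are the usual period coordinates with the residues fixed (see \cite[\S4]{BS}). Thus the Gauss--Manin derivative of $\theta$ is an algebraic isomorphism $TS\cong H_\C$. For fixed $X$, the normalized differentials form an affine space over the $d$-dimensional space $Q(X)$ of integrable holomorphic quadratic differentials on the punctured surface. The derivative of $\omega$ in the direction $\phi\in Q(X)$ is the holomorphic form $\phi/2\omega$. Therefore
\begin{equation}\label{eq:vertical}
\text{the tangent space to the fibre of $\varpi$ is }H^{1,0}.
\end{equation}

\subsection{Cells and slices}
A point of $S$ is Strebel exactly when $\theta$ is real. Indeed, if $\theta$ is real, then $\mathrm{Re}\,\omega$ has a primitive with $u\circ\iota=-u$. This vanishes at the zeros of $\omega$ because $\iota$ fixes them, and Lemma \ref{lem:harm} applies.

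At a Strebel point the spine is trivalent. The differences of the two lifts of the edges form a basis of $H_1(Y\setminus P;\Q)^-$, on which $\theta$ takes the values $\pm2x_e$. So the Strebel locus in $S$ is a finite disjoint union of copies of the polytopes $\Pi_\Gamma$. (The level structure removes the automorphisms.) We call these copies \textit{cells}. A cell $\Pi$ is a real-analytic submanifold of $S$, and $\theta$ identifies it with an open convex subset of $\A_\R$. We call a point of $S$ \textit{special} if $\theta$ is rational there. The special points of $S$ map onto those of $\M_{g,n}$.

\begin{defn}
A \textit{slice} is a set $(x+E)\cap\Pi$, where $\Pi$ is a cell, $x\in\Pi$, and $E\subset H_\R$ is a linear subspace, called its \textit{direction}. The slice is \textit{rational} if it contains a special point and $E$ is defined over $\Q$.
\end{defn}

If a closed subvariety of $S$ contains a nonempty open subset of a slice, then by analytic continuation it contains the whole slice. It also contains the germ of $x+E_\C$ at each point $x$ of the slice.

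\begin{lem}\label{lem:def}
If $Z\subset S$ is a subvariety and $\Pi$ is a cell, then $Z\cap\Pi$ is definable in the edge length coordinates.
\end{lem}

\begin{proof}
Cover $S$ by finitely many simply connected semi-algebraic open sets. On each of them, the coordinates of $\theta$ in a flat rational basis are definable, by \cite[Theorem 1.2]{BM}. So the locus where they are real is definable and has finitely many components. On each component the edge lengths are fixed linear combinations of these coordinates.
\end{proof}

\section{Examples}

\subsection{Covering constructions}
Let $X\to X_0$ be a cover branched only over the marked points of $X_0$, and mark all their preimages. A Strebel differential on $X_0$ pulls back to one on $X$, with the perimeters multiplied by the ramification indices. The spine of $X$ is an unbranched cover of the spine of $X_0$. As $X_0$ varies we get a special subvariety for these perimeters. Its equations say that edges in the same fibre have the same length.

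\subsection{One marked point}
When $n=1$, the special points do not depend on $a_1$. The covers of degree $2g-1$ of a torus that are totally ramified over one point, and unramified elsewhere, give special curves in $\M_{g,1}$. So the exceptions in Theorem \ref{thm:main} occur in every genus $g\geq 2$.

\section{Outline of the proof}

\textbf{Step 1.} \textit{(Finite places)} At a place above a prime $\ell$, we bound $\log|f|$ on the graph $\mathcal G_v$ in terms of the powers of $\ell$ that divide its slopes.

\smallskip
\textbf{Step 2.} \textit{(The height bound)} We apply the product formula to the leading coefficient of $f$ at a zero. The places where $\mathcal G_v$ is long contribute at most half of the height. At the other places there are few possible graphs, hence few possible slopes.

\smallskip
\textbf{Step 3.} \textit{(Galois orbits)} The divisor $\Delta$ is a torsion point on a Jacobian of small height. This gives Theorem \ref{thm:galois}.

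\smallskip
\textbf{Step 4.} \textit{(Semi-algebraic families)} The Zariski closure in $S$ of a semi-algebraic family of spines is linear in period coordinates.

\smallskip
\textbf{Step 5.} \textit{(Linearity)} By point counting and an induction on dimension, the same holds for any subvariety of $S$ with dense special points.

\smallskip
\textbf{Step 6.} \textit{(Teichm\"uller disks)} Scaling the residues to zero produces Teichm\"uller disks, which fill out the image in $\M_{g,n}$.

\section{Step 1: An estimate at the finite places}

In this section and the next, $(Y,f)$ is as in Theorem \ref{thm:height}, defined over $K$, and $C$ denotes constants depending only on $\gamma$ and $k$. Put
\[
P=f^{-1}\{0,\infty\},\qquad m_p=\mathrm{ord}_pf,\qquad\omega=df/f,
\]
and let $R$ be the set of zeros of $\omega$. Then $\#R\leq2\gamma-2+k$, and $f=1$ on $R$. After an extension of $K$ of degree at most $C$, the points of $P\cup R$ and the $15$-torsion of the Jacobian are rational. Then $(Y,P)$ and $(Y,P\cup R)$ both have stable models over $\mathcal O_K$.

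Fix a finite place $v$, and regard $\mathcal G_v$ as a skeleton of the Berkovich curve of $Y$ over a completed algebraic closure of $K_v$. We recall the slope formula (see \cite{BPR}). The function $\varphi=\log|f|_v$ factors through the retraction to $\mathcal G_v$. It is affine with integer slope on each edge and leg, and its outward slope on the leg of $p$ is $-m_p$. The outward slopes at each vertex add up to zero.

Thus the slopes are the currents in an electrical network with prescribed sources of total strength $M$. They have absolute value at most $M$. They are determined by the integers $m_p$ and the metric graph $\mathcal G_v$ up to scale. Let $\mathcal S_v$ be the set of absolute values of the nonzero slopes on edges and legs.

\begin{prop}\label{prop:local}
At every vertex $x$ of $\mathcal G_v$,
\[
|\varphi(x)|\leq CM\sum_{s\in\mathcal S_v}\log\frac1{|s|_v}.
\]
\end{prop}

\begin{proof}
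Let $\mathcal G'$ be the skeleton of the stable model of $(Y,P\cup R)$. It has at most $C$ edges, and its vertices include those of $\mathcal G_v$. The slope of $\varphi$ on an edge of $\mathcal G'$ is zero or lies in $\pm\mathcal S_v$.

An edge of $\mathcal G'$ corresponds to an open annulus $|\pi|_v<|t|_v<1$ on which $f$ and $\omega$ have neither zeros nor poles. There $f=\alpha t^s(1+\eta)$, where $\alpha$ is a constant, $|\eta|_v<1$, and $\pm s$ is the slope. Hence
\[
\omega=\psi\,\frac{dt}t,\qquad \psi=s+t\frac{d}{dt}\log(1+\eta)=s+\frac{t\eta'}{1+\eta}.
\]
The first expression for $\psi$ shows that the constant term of its Laurent series is $s$. The second shows that $|\psi|_v\leq1$. Since $\psi$ has no zeros, one term of its Laurent series dominates throughout the annulus, say $\beta t^\kappa$. Therefore
\begin{equation}\label{eq:annulus}
|s|_v\leq|\beta|_v\,\rho^{\kappa}\leq1\qquad\text{for }|\pi|_v<\rho<1 .
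\end{equation}
Call the edge \textit{vertical} if $\kappa\neq0$, as in the theory of twisted differentials \cite{BCGGM}. If $s\neq0$, then (\ref{eq:annulus}) shows that a vertical edge has length at most $\log(1/|s|_v)$. So $\varphi$ changes along it by at most $M\log(1/|s|_v)$. If $s=0$, then $\varphi$ is constant along the edge.

At a vertex carrying a point $z\in R$ we have $\varphi=0$. This is because $f$ has no zero or pole on the residue disk of $z$, and $f(z)=1$. It remains to show that every vertex is joined to such a vertex by vertical edges.

Let $\Theta$ be a component of the graph obtained from $\mathcal G'$ by deleting the non-vertical edges. For a vertex $y\in\Theta$, a scalar multiple of $\omega$ reduces to a nonzero meromorphic form on the normalization of the corresponding component of the special fibre, of genus $\gamma_y$. At the marked points, this form has the same orders as $\omega$. At the two branches of a node the orders are $\kappa-1$ and $-\kappa-1$. There are no other zeros or poles. Add the degrees of these forms over $y\in\Theta$. The terms $\pm\kappa$ cancel or vanish, and we get
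\[
\sum_{y\in\Theta}\big(2\gamma_y-2+\nu_y\big)=\sum_{z\in R\text{ on }\Theta}\mathrm{ord}_z\,\omega ,
\]
where $\nu_y$ counts the branches of nodes and the points of $P$ at $y$. If $\Theta$ carried no point of $R$, every term on the left would be positive by stability, and the right side would be zero. So $\Theta$ carries a point of $R$.
\end{proof}

\section{Step 2: The height bound}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Choose a zero $p$ of $f$ with $m_p\geq M/k$, and order $P$ so that $p$ is last. Let $\xi\in(T_p^*Y)^{\otimes m_p}$ be the leading coefficient of $f$ at $p$.

At an infinite place, the component $U$ of $\{|f|<1\}$ containing $p$ covers $\mathbb D$ with branching only over $0$. So $f=t^{m_p}$ for a conformal isomorphism $t:U\to\mathbb D$, and $\xi=(dt)^{m_p}$. Lemma \ref{lem:arch} gives $-\log\|\xi\|_v\leq Cm_p$.

At a finite place, $f$ is the product of $t^{m_p}$ and a nowhere vanishing function on the residue disk $|t|_v<1$ of $p$. Hence $\log\|\xi\|_v=\varphi(x_p)$, where $x_p$ is the vertex of $\mathcal G_v$ carrying $p$. Put $\epsilon_v=|\varphi(x_p)|/m_p$. By Proposition \ref{prop:local},
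\begin{equation}\label{eq:eps}
\epsilon_v\leq C\sum_{s\in\mathcal S_v}\log\frac1{|s|_v}\leq C\log M .
\end{equation}
Lemma \ref{lem:heights} now gives a constant $C_1$ such that $h=h(Y,P)$ satisfies
\[
h\leq C_1\Big(1+\sum_{v\nmid\infty}w_v\epsilon_v\Big),\qquad\sum_{v\nmid\infty}w_v\Lambda_v\leq C_1h .
\]
Call a finite place \textit{short} if $\Lambda_v\leq2C_1^2\epsilon_v$. By the second inequality, the other finite places contribute at most $h/2$ to the right side of the first. Thus
\begin{equation}\label{eq:short}
h\leq2C_1\Big(1+\sum_{v\text{ short}}w_v\epsilon_v\Big).
\end{equation}

Let $v$ be a short place above $\ell$, with ramification index $e_v\leq D$. The edge lengths of $\mathcal G_v$ are positive integer multiples of $(\log\ell)/e_v$. By (\ref{eq:eps}) these integers are at most $CD\log M$. A stable graph has at most $3\gamma-3+k$ edges. So, up to scale, at most $C(D\log M)^{3\gamma-3+k}$ metric graphs with labelled legs occur at all the short places together. Each graph determines its slopes. Hence the set $\mathcal S=\bigcup_{v\text{ short}}\mathcal S_v$ satisfies
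\[
\#\mathcal S\leq C(D\log M)^{3\gamma-3+k}.
\]
By (\ref{eq:eps}) and the product formula,
\[
\sum_{v\text{ short}}w_v\epsilon_v\leq C\sum_{s\in\mathcal S}\sum_{v\nmid\infty}w_v\log\frac1{|s|_v}=C\sum_{s\in\mathcal S}\log s\leq C\,\#\mathcal S\,\log M .
\]
With (\ref{eq:short}) this gives $h\leq C(D\log M)^{3\gamma-2+k}$. The theorem follows from the last part of Lemma \ref{lem:heights}.
\end{proof}

\section{Step 3: Galois orbits}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Here $C$ depends only on $g$ and the $a_i$. The point $X$ is algebraic by Lemma \ref{lem:belyi}. Let $D_0$ be its degree. By adding a level structure, we obtain a model of the pointed curve $X$ over a field of degree at most $CD_0$. The Strebel differential $q$ is defined over the same field, since its conjugates over that field are Strebel by Lemma \ref{lem:belyi}, and the Strebel differential is unique.

Pass to a field $K$ of degree $D\leq CD_0$ over which $Y$, $\omega$ and each zero and pole of $\omega$ are defined, and $\mathrm{Jac}\,Y$ is semistable. The function $f$ of (\ref{eq:belyi}) is then defined over $K$, and has degree at most $N\sum a_i$.

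Let $m$ be the order of $\Delta$ in $\mathrm{Jac}\,Y$. It divides $N$. If $Y$ has genus zero, then $m=1$. Otherwise Theorems \ref{thm:height} and \ref{thm:remond} give
\[
m\leq C(D\log 2N)^C .
\]
Let $f_0\in K(Y)$ have divisor $m\Delta$ and equal $1$ at one zero of $\omega$. Then $f=f_0^{N/m}$, so the values of $f_0$ at the zeros of $\omega$ are roots of unity in $K$. They generate a group of order $m'\leq2D^2$. The function $f_0^{m'}$ satisfies (\ref{eq:belyi}) with $mm'$ in place of $N$. Since $N$ is the least denominator, Lemma \ref{lem:belyi} gives
\[
N\leq mm'\leq C(D_0\log2N)^C ,
\]
and the theorem follows.
\end{proof}

\section{Step 4: Semi-algebraic families of spines}

Bakker and Tsimerman \cite{BT} used Theorem \ref{thm:as} to prove an Ax--Lindemann theorem for abelian differentials. In our setting the periods are real, and this forces the Zariski closure to be linear.

\begin{prop}\label{prop:al}
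Let $B$ be a connected semi-algebraic real-analytic submanifold of a cell $\Pi$, and let $W$ be its Zariski closure in $S$. Then there is a slice $F$ with $B\subset F\subset W$ and $\dim_\R F=\dim_\C W$. The direction of $F$ is defined over $\Q$, and is a Hodge substructure of $H$ at every point of $F$.
\end{prop}

\begin{proof}
Since $B$ is connected and analytic, $W$ is irreducible and every nonempty open subset of $B$ is Zariski dense in $W$. Choose $x\in B$ in the smooth locus of $W$. Let $W'$ be a connected finite \'etale cover of that locus on which the algebraic monodromy group $\G$ of $\V$ is connected. Lift the germ of $B$ at $x$ to $W'$.

The group $\G$ acts on $\A$ by affine maps. Its translations form a $\G$-invariant rational subspace $E\subset H$. Since $E=\mathrm{Lie}\,\G\cap\mathrm{Hom}(\Q(-1),H)$, it is a sub-variation by (H3). The quotient $\G/E$ is the algebraic monodromy group of $H$, and is reductive by (H1).

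\smallskip
\textit{Claim 1. The image of $\theta$ in $(\V/E)_\C$ is flat on $W'$.}

An extension of $\Q(-1)$ by a Hodge structure of types $(1,0)$ and $(0,1)$ contains exactly one real vector in $F^1$ with $r=1$. Indeed, the vectors in $F^1$ with $r=1$ form an affine space over the $(1,0)$ part, and taking imaginary parts maps the $(1,0)$ part bijectively to the real vectors of weight one. Let $\beta$ be the section of $(\V/E)_\R$ obtained in this way.

Since $\G/E$ is reductive, the $\G$-invariant part of $\V/E$ surjects onto $\Q(-1)$. By (H2) it is a constant mixed Hodge substructure. By uniqueness, its distinguished real vector is $\beta$. So $\beta$ is flat, and hence algebraic. Along $B$ the class $\theta$ is real and lies in $F^1$, so $\theta\equiv\beta$ modulo $E_\C$ there. By Zariski density this holds on all of $W'$, which proves the claim.

Thus $W$ is contained in $x+E_\C$ near $x$, and $\dim W\leq\dim E$.

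\smallskip
\textit{Claim 2. $\dim W\geq\dim E$.}

Let $\Omega\to W'$ be the torsor of \S2.3. By Claim 1, the algebraic map $\mu(w,\tau)=\tau\theta(w)$ takes $\Omega$ into $x+E_\C$. It is equivariant for $E_\C\subset\G(\C)$, so $\Omega\cong\mu^{-1}(x)\times E_\C$. Let $j=\dim_\R B$, and let $B^*$ be the Zariski closure of the germ of $B$ in the affine space $x+E_\C$. Since $B$ is semi-algebraic, $\dim_\C B^*=j$. So $T=\mu^{-1}(B^*)$ satisfies
\[
\dim T=\dim W+\dim\G-\dim E+j .
\]
The complexification of the germ of $B$ has complex dimension $j$ and lies in $W$. It lifts to $T\cap\Sigma$. Theorem \ref{thm:as} gives $\dim T\geq j+\dim\G$, which is the claim.

\smallskip
Hence $W$ coincides with $x+E_\C$ near $x$. Put $F=(x+E_\R)\cap\Pi$. The inclusions $B\subset F\subset W$, and the fact that $E$ is a Hodge substructure along $F$, hold near $x$. They hold everywhere by analytic continuation.
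\end{proof}

\section{Step 5: Linearity}

\begin{thm}\label{thm:linear}
Let $Z\subset S$ be an irreducible closed subvariety in which the special points are Zariski dense. Then $Z$ contains a rational slice of real dimension $\dim_\C Z$.
\end{thm}

We use induction on $\dim Z$. The case of a point is clear, so assume that $\dim Z>0$.

\begin{lem}\label{lem:count}
The special points that lie on slices of positive dimension contained in $Z$ are Zariski dense in $Z$.
\end{lem}

\begin{proof}
Let $Z_0$ be the Zariski closure of these points. Both $Z$ and $Z_0$ are closures of sets of algebraic points, so they are defined over a number field $K_0$. Let $z\in Z$ be a special point with denominator $N$. By Lemma \ref{lem:belyi}, its conjugates over $K_0$ are special points of $Z$ with the same denominator. By Theorem \ref{thm:galois} there are at least $cN^\delta/[K_0:\Q]$ of them. They are rational points of height at most $N\max a_i$ in the finitely many sets $Z\cap\Pi$, which are definable by Lemma \ref{lem:def}.

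Apply Theorem \ref{thm:pw} with $\epsilon=\delta/2$. If $N$ is large, some conjugate lies on a connected semi-algebraic subset of $Z\cap\Pi$ of positive dimension. It is then in the closure of a semi-algebraic analytic arc in $Z\cap\Pi$. By Proposition \ref{prop:al} this arc lies in a slice contained in $Z$. Slices are closed in $\Pi$, so the conjugate lies in $Z_0$, and hence so does $z$. Thus $Z_0$ contains all but finitely many special points of $Z$, and $Z_0=Z$.
\end{proof}

\begin{lem}\label{lem:fib}
There is a smooth irreducible variety $Z'$, \'etale over the smooth locus of $Z$, which carries:
\begin{enumerate}
\item an orthogonal splitting $H=E\oplus E^\perp$ of rational variations of Hodge structure, with $E\neq0$;
\item a smooth surjective morphism $\pi:Z'\to T$ with connected fibres, whose relative tangent bundle is $E_\C$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a slice that is maximal among the slices contained in $Z$. Apply Proposition \ref{prop:al} to it. By maximality, its direction is rational and is a Hodge substructure at each of its points, and its Zariski closure has the same dimension as its direction.

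In each cell, the directions of the maximal slices therefore form a countable definable set. As in \cite{PZ}, we conclude that this set is finite. For each direction, the union of the corresponding maximal slices is definable. So by Lemma \ref{lem:count} there are a cell $\Pi$, a rational subspace $E\neq0$, and a connected real-analytic submanifold $B\subset Z\cap\Pi$, such that $B$ is Zariski dense in $Z$ and each point of $B$ lies on a maximal slice of direction $E_\R$.

Let $\pr:H\to E$ be the projection that is orthogonal for the intersection form. An integer multiple of $\pr$ is a flat integral Hodge class in $\mathrm{End}(H)$ along $B$. So $B$ lifts to the variety in (H4). The Zariski closure of the lift is irreducible, and is finite and surjective over $Z$. Let $Z'$ be a dense open subset of it that is \'etale over the smooth locus of $Z$. Then (1) holds on $Z'$. Let $B'$ be the part of the lift of $B$ that lies in $Z'$. Every proper closed subvariety of $Z'$ meets $B'$ in a nowhere dense set.

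The inclusion $E_\C\subset TZ'$ is an algebraic condition, and it holds on $B'$. Hence it holds everywhere. Since $E_\C$ is flat, it defines an algebraic foliation of $Z'$, whose leaves are locally translates of $E_\C$. The leaves through points of $B'$ have Zariski closures of dimension $\dim E$.

Outside a countable union of proper subvarieties, the codimension of the Zariski closure of a leaf equals the transcendence degree of the field of rational first integrals \cite{Bon}. By Baire's theorem such a union does not contain $B'$. So this transcendence degree is $\dim Z'-\dim E$. The field of first integrals is algebraically closed in $\C(Z')$. After shrinking $Z'$, it therefore defines a morphism as in (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Call a point of $Z'$ special if its image in $S$ is special. These points are Zariski dense. Fix one of them, $z_0$. We shall construct an algebraic transversal to the fibres of $\pi$ through $z_0$ that also has dense special points.

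Let $J\to Z'$ be the family of Prym varieties of $Y\to X$, and let $J^\natural$ be its universal vector extension \cite{MM}. Analytically $J^\natural=H_\C/H_\Z$. Algebraically it is the identity component of the group of anti-invariant line bundles with connection on $Y$. The connection $d-2\omega$ has integer residues, so it extends to a holomorphic connection on a line bundle. This defines an algebraic section $\sigma$ of $J^\natural$. It is the class of $2\theta-\theta_0$, where $\theta_0\in\V$ is any integral class with $r=2$. (To find $\theta_0$, take an integral class on $Y\setminus P$ with residue divisor $\Delta$ and subtract its image under $\iota$.)

The point $\sigma(z_0)$ is torsion. Choose $m\geq1$ such that $m\,\pr$ is an endomorphism of $J$ that kills $\sigma(z_0)$. Let $Z_1$ be the component through $z_0$ of the algebraic set
\[
\{z\in Z': (m\,\pr)\,\sigma(z)=0\}.
\]
Locally this set is defined by fixing $\theta$ modulo $E^\perp_\C$ at a rational value. Since $Z'$ is locally invariant under translation by $E_\C$, it is locally the product of $Z_1$ and $E_\C$. So $\pi:Z_1\to T$ is \'etale, and $\pi(Z_1)$ is open and dense in $T$.

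Let $z\in Z'$ be special with $\pi(z)\in\pi(Z_1)$, and choose $z_1\in Z_1$ in the same fibre. Along this connected fibre, $\theta$ is flat modulo $E_\C$. So $\theta(z_1)$ is rational modulo $E_\C$. It is also rational modulo $E_\C^\perp$, and hence $z_1$ is special. The points $\pi(z)$ are Zariski dense in $T$, so the points $z_1$ are Zariski dense in $Z_1$.

Let $Z_1^*$ be the closure of the image of $Z_1$ in $S$. It has dimension $\dim Z-\dim E$. By induction it contains a rational slice of that dimension, with direction $E'$. The special points of this slice are Zariski dense in $Z_1^*$. So one of them, say $y$, is a smooth point of $Z_1^*$ and is the image of a point of $Z_1$. At that point, the germ of $Z_1$ is $y+E'_\C$ and the germ of $Z'$ is $y+(E'_\C\oplus E_\C)$. Thus $Z$ contains the rational slice through $y$ with direction $E'\oplus E_\R$, which has dimension $\dim Z$.
\end{proof}

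\section{Step 6: Teichm\"uller disks}

The argument of this section is modelled on the dimension criterion for totally geodesic subvarieties in \cite{MMW}.

\begin{prop}\label{prop:tg}
Let $Z\subset S$ be an irreducible closed subvariety containing a slice of real dimension $\dim_\C Z$, and let $V$ be the closure of $\varpi(Z)$. Then $\dim Z=2\dim V$, and $V$ is totally geodesic.
\end{prop}

\begin{proof}
The slice is Zariski dense in $Z$. By Proposition \ref{prop:al}, its direction $E$ is a Hodge substructure at each of its points, and so has even dimension $2b$. By (\ref{eq:vertical}), at the smooth points of $Z$ on the slice, the vertical part of $TZ=E_\C$ is $E^{1,0}$. Hence $\dim V=b$, and the general fibre of $Z\to V$ has dimension $b$. We may assume that $b>0$.

\smallskip
\textit{Affine deformations.} Let $S^+=\C^*\times S$, where $(\lambda,X,q)$ stands for the differential $\lambda^2q$ with the square root $\lambda\omega$. The class $[\lambda\omega]\in\V_\C$ gives local coordinates on $S^+$. Put $Z^+=\C^*\times Z$. By analytic continuation, the smooth locus of $Z^+$ is locally a linear subspace of $\V_\C$ defined over $\R$. Each analytic branch of $Z^+$ at any point contains an open piece of the smooth locus. So each branch is such a subspace.

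Let $(X,q')\in Z^+$ have period class $v$, and let $\zeta\in\mathbb D$. The affine deformation with Beltrami coefficient $\zeta\,\overline{q'}/|q'|$ takes half-infinite cylinders to half-infinite cylinders. It gives a point of $S^+$ with period class $v+\zeta\bar v$. The set of $\zeta$ for which this point lies in $Z^+$ is closed. It is also open, because a subspace defined over $\R$ that contains $v+\zeta\bar v$ contains both $v$ and $\bar v$. Hence this set is all of $\mathbb D$.

\smallskip
\textit{Letting the residues vanish.} Let $\widetilde V$ be the preimage of $V$ in the Teichm\"uller space $\mathcal T_{g,n}$, and let $\widetilde V_0$ be an irreducible component of it. Consider a point $X\in\widetilde V_0$ that is a smooth point of $\widetilde V$, and over whose image in $V$ the fibre of $Z$ has dimension $b$. Such points are dense in $\widetilde V_0$.

A $b$-dimensional component of the fibre is a locally closed subvariety of an affine space over $Q(X)$. Let $\mathcal C\subset Q(X)$ be its cone at infinity. This is the set of limits of $t_jq_j$, with $q_j$ in the component and $t_j\to0$ in $\C^*$. It is a closed algebraic cone of pure dimension $b$.

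If $0\neq\phi=\lim t_jq_j$, then for each $\zeta\in\mathbb D$,
\[
\zeta\,\frac{\overline{t_jq_j}}{|t_jq_j|}\longrightarrow\zeta\,\frac{\bar\phi}{|\phi|}\qquad\text{almost everywhere.}
\]
So the corresponding points of $\mathcal T_{g,n}$ converge. They lie in the closed set $\widetilde V$, because $(X,t_jq_j)\in Z^+$. Hence the Teichm\"uller disk of $\phi$ lies in $\widetilde V$. It is irreducible and passes through $X$, so it lies in $\widetilde V_0$.

\smallskip
\textit{The disks fill $\widetilde V_0$.} Teichm\"uller's homeomorphism $Q(X)\to\mathcal T_{g,n}$ now restricts to a closed embedding $\mathcal C\to\widetilde V_0$. As $\widetilde V_0$ is irreducible of dimension $b$, the Borel--Moore fundamental class of $\mathcal C$ maps to an integer multiple of that of $\widetilde V_0$. By invariance of domain, the embedding is a local homeomorphism at the smooth points of $\mathcal C$ near $0$. So the multiple is nonzero, and the embedding is onto.

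Therefore $\widetilde V_0$ contains the Teichm\"uller disk through $X$ and any other point of $\widetilde V_0$. By continuity this holds for all $X\in\widetilde V_0$.
\end{proof}

\section{Summary of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the special points are Zariski dense in $V$. Take the Zariski closure of the set of special points of $S$ lying over $V$, and let $Z$ be an irreducible component that dominates $V$. The special points are dense in $Z$. By Theorem \ref{thm:linear}, $Z$ contains a rational slice $F$ of real dimension $\dim Z$. By Proposition \ref{prop:tg}, this dimension is $2\dim V$, so $V$ is special. The same proposition shows that $V$ is totally geodesic.

Conversely, let $V$ be special of dimension $b$, and let $F$ be as in the definition. The map $\Phi_\Gamma$ is a quotient by a finite group followed by an embedding. So $\Phi_\Gamma(F)$ has topological dimension $2b$, and lies in no proper subvariety of $V$. The rational points are dense in $F$, so the special points are Zariski dense in $V$. By the first paragraph, $V$ is totally geodesic.

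Finally, a totally geodesic curve is the image of a Teichm\"uller disk. That is, it is a Teichm\"uller curve.
\end{proof}

\section{Applications and questions}

\subsection{Finiteness}
Theorem \ref{thm:galois} shows that, for fixed perimeters, only finitely many points of $\M_{g,n}$ of bounded degree over $\Q$ have a rational spine. Theorem \ref{thm:main} gives a finiteness statement with no bound on the degree.

\begin{cor}
A complete subvariety of $\M_{g,n}$ contains only finitely many special points. In particular, on a compact Riemann surface $X$ of genus at least two there are only finitely many points $p$ for which the spine of $(X,p)$ is trivalent with commensurable edge lengths.
\end{cor}

\begin{proof}
Otherwise the subvariety contains a totally geodesic subvariety of positive dimension, and so the image of a Teichm\"uller disk. Such an image leaves every compact set, since one can pinch a flat cylinder \cite{Mas}. For the second statement, take the image of $X$ in $\M_{g,1}$.
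\end{proof}

\subsection{Transcendence of the gluing map}
Propositions \ref{prop:al} and \ref{prop:tg} make no rationality assumption. Together they give:

\begin{cor}
Let $B$ be a connected semi-algebraic real-analytic submanifold of $\Pi_\Gamma$, for example a line segment. Then the Zariski closure of $\Phi_\Gamma(B)$ in $\M_{g,n}$ is totally geodesic.
\end{cor}

\subsection{Other spines}
Theorem \ref{thm:galois} allows any valence, and Theorem \ref{thm:height} allows the multiplicities of the zeros and poles to vary freely. Steps 4--6 are more restrictive. At vertices of even valence the edge lengths involve relative periods, and the variation $\V$ no longer records all of them.

\begin{ques}
What are the Zariski closures of sets of rational spines of arbitrary valence, or with varying perimeters? Is every special subvariety a locus of branched covers?
\end{ques}

For the half-plane differentials of \cite{Gup} and \cite{GW}, the class of $\sqrt q$ need not lie in $F^1$. So the proof of Claim 1 in \S9 does not apply to them.

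\begin{ques}
Is the Zariski closure of a linear family of half-plane surfaces, in its stratum, linear in period coordinates?
\end{ques}

\end{document}
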